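\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\bR{\mathbb R}\def\bZ{\mathbb Z}\def\bN{\mathbb N}\def\bE{\mathbb E}\def\bP{\mathbb P}
\def\cM{\mathcal M}\def\cK{\mathcal K}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cD{\mathcal D}\def\cW{\mathcal W}
\def\bx{\mathbf x}\def\by{\mathbf y}\def\bz{\mathbf z}\def\bv{\mathbf v}\def\bh{\mathbf h}
\def\bu{\mathbf u}\def\bb{\mathbf b}\def\be{\mathbf e}\def\bff{\mathbf f}
\def\balp{{\boldsymbol\alpha}}\def\bgam{{\boldsymbol\gamma}}
\def\eps{\varepsilon}\def\del{\delta}\def\lam{\lambda}\def\ome{\omega}
\def\d{\,\mathrm d}\def\vol{\operatorname{vol}}
\def\le{\leqslant}\def\ge{\geqslant}

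\begin{document}

\title[Approximation by primes on manifolds]{Higher-order uniformity and diophantine approximation by primes on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J83 (primary); 11B30, 11P32 (secondary)}
\keywords{Diophantine approximation, manifolds, primes, Gowers norms}

\begin{abstract}
We show that almost every point on a non-degenerate submanifold of $(0,\infty)^k$ can be approximated, with a power saving, by rational points whose denominator and numerators are all prime. This extends a theorem of Harman and Jones from the planar curves $(x,x^a)$ to all non-degenerate manifolds. We obtain the simultaneous exponent $1/(2k-1)$, and the best possible multiplicative exponent. The proof combines the geometry of numbers with higher-order Fourier analysis.
\end{abstract}

\maketitle

\section{Introduction}

By Dirichlet's theorem, for any $\bx\in\bR^k$ the system
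\[
|q_0x_i-q_i|\le q_0^{-1/k}\qquad(1\le i\le k)
\]
has integer solutions with $q_0$ arbitrarily large. The study of such inequalities with every variable prime goes back to Ramachandra \cite{Ram}. For a specific point, such as $x=\sqrt2$, this is a problem akin to the twin prime problem.

More can be said about generic points. For $\bx\in(0,\infty)^k$, let $\ome_\bP(\bx)$ and $\ome^\times_\bP(\bx)$ be the suprema of the real numbers $\kappa$ for which
\[
\max_{1\le i\le k}|p_0x_i-p_i|<p_0^{-\kappa}
\qquad\text{and}\qquad
\prod_{i=1}^k|p_0x_i-p_i|<p_0^{-\kappa},
\]
respectively, have solutions in primes $p_0,\ldots,p_k$ with $p_0$ arbitrarily large. Harman \cite{Har} for $k=1$, and Jones \cite{Jon} in general, proved Khintchine-type theorems in primes. These imply that $\ome_\bP(\bx)=1/k$ and $\ome_\bP^\times(\bx)=1$ for Lebesgue almost all $\bx$.

\subsection{Diophantine approximation on manifolds}

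A smooth submanifold $\cM$ of $\bR^k$ is \emph{non-degenerate} if, at almost every point, the partial derivatives of positive order of a local parametrisation span $\bR^k$. Any connected analytic manifold that is not contained in a hyperplane is an example. Write $\|\cdot\|$ for the distance to $\bZ$.

\begin{thm}[Kleinbock--Margulis \cite{KM}, 1998]\label{KMthm}
Let $\cM\subseteq\bR^k$ be non-degenerate, and let $\eps>0$. For almost all $\bx\in\cM$, only finitely many $q\in\bN$ satisfy
$\|qx_1\|\cdots\|qx_k\|<q^{-1-\eps}$.
\end{thm}

Khintchine's theorem is now also known on these manifolds, by work of Beresnevich--Yang \cite{BY} and Beresnevich--Datta \cite{BD}. For primes, Theorem \ref{KMthm} gives $\ome_\bP\le1/k$ and $\ome_\bP^\times\le1$ almost everywhere on $\cM$. The difficulty is to produce any solutions.

\subsection{Approximation by primes on manifolds}

The first result of this kind concerned power curves.

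\begin{thm}[Harman--Jones \cite{HJ}, 2002]\label{HJthm}
Let $a>1$ and $\tau<3/16$. For almost all $x>0$, there are infinitely many triples of primes such that
\[
0<p_0x-p_1<p_0^{-\tau},\qquad 0<p_0x^a-p_2<p_0^{-\tau}.
\]
\end{thm}

Here we follow the quotation in \cite{Jia2}; the version quoted in \cite{BG} has $1/6$ in place of $3/16$. Baier and Ghosh \cite{BG}, and later Jiang \cite{Jia1}, studied analogous questions on lines, and Ghosh \cite[\S7]{Gho} surveys the area. Very recently, Jiang returned to power curves.

\begin{thm}[Jiang \cite{Jia2}, 2026+]\label{Jthm}
Theorem \ref{HJthm} holds for all $\tau<1/2$ if $p_2$ is only required to be an integer. Assuming the density hypothesis for $\zeta(s)$, it holds for all $\tau<1/2$ with three primes.
\end{thm}

Jiang also reports an unpublished, unconditional proof for three primes when $\tau<3/10$, and points out that a recently announced proof of the Riemann hypothesis would, if confirmed, supply the density hypothesis. His three-prime argument rests on the fact that $\log p_0$, $\log p_1$ and $\log p_2$ approximately satisfy a single linear equation. This is special to power curves. On a curve in $\bR^k$, one has to make $k+1$ variables prime with only two degrees of freedom, and to our knowledge no curve with $k\ge3$ has been treated.

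\begin{prob}\label{problem}
Does the Harman--Jones theorem hold, with some positive exponent and all $k+1$ variables prime, on every non-degenerate submanifold of $(0,\infty)^k$?
\end{prob}

We prove that it does.

\begin{thm}[Weighted approximation by primes]\label{main}
Let $k\ge2$, let $\cM\subseteq(0,\infty)^k$ be a smooth, non-degenerate manifold, and let $\bgam\in\bR^k$. Suppose
\begin{equation}\label{range}
0<\tau<\frac1{2k-1},\qquad 0<\sigma<1-(k-1)\tau.
\end{equation}
Then, for almost all $\bx\in\cM$, there are infinitely many tuples $(p_0,\ldots,p_k)$ of primes such that
\[
0<p_0x_1-p_1-\gamma_1<p_0^{-\sigma},\qquad
0<p_0x_i-p_i-\gamma_i<p_0^{-\tau}\quad(2\le i\le k).
\]
\end{thm}

\begin{rem}
For every admissible $\tau$, the range of $\sigma$ is best possible up to the endpoint. Indeed, if $\bgam=\mathbf0$ and $\sigma+(k-1)\tau>1$ then, by Theorem \ref{KMthm}, almost every point admits only finitely many solutions, even in integers.
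\end{rem}

\begin{cor}[Exponents]\label{exponents}
For $\cM$ as above and almost all $\bx\in\cM$,
\[
\frac1{2k-1}\le\ome_\bP(\bx)\le\frac1k,\qquad\ome_\bP^\times(\bx)=1.
\]
\end{cor}

\begin{cor}[The Veronese curve]\label{veronese}
For almost all $x>0$ and every $k\in\bN$, there are infinitely many primes $p$ such that
$\lfloor px\rfloor,\lfloor px^2\rfloor,\ldots,\lfloor px^k\rfloor$
are all prime.
\end{cor}

\begin{rem}
For $k=2$ the simultaneous exponent is $1/3$, on every non-degenerate planar curve. On power curves this exceeds $3/16$ and $3/10$, but not the conditional exponent $1/2$ of Theorem \ref{Jthm}. We do not expect $1/(2k-1)$ to be sharp.
\end{rem}

\subsection{The method}

By fibering, we may take $\cM$ to be a curve with parameter $t$. At height $N$, we count solutions with a weight $\lam$ that detects primes, obtaining a function $S_\lam(t)$. We normalise it so that the volume heuristic predicts the value $1$. A sieve majorant $\nu$ gives a second function $S_\nu(t)$. The plan is as follows.
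\begin{enumerate}[(1)]
\item\label{st1} Show that $S_\nu(t)$ is close to $1$ for most $t$.
\item\label{st2} Bound the error in a local first moment of $S_\lam$ by box norms of $\lam-1$, taken along progressions that depend on $t$.
\item\label{st3} Show that these box norms are small on average over $t$.
\end{enumerate}
A density argument, of the kind used in \cite{HJ,Jia2}, then gives full measure.

Put $\del=N^{-\tau}$. Following Beresnevich and Yang \cite{BY}, we discard a small part of the curve and linearise the rest. The cone over the curve stays within $\del$ of a tangent plane on a strip of width about $(N\del)^{1/2}$. In the $\del$-neighbourhood of this strip, around $(N\del)^{1/2}\del^{k-1}$ lattice points share any given coordinate. This is a positive power of $N$ exactly when $\tau<1/(2k-1)$. We can then eliminate the coordinates one at a time by Cauchy--Schwarz, as Green and Tao \cite{GT} do for linear equations and Walker \cite{Wal} does for linear inequalities.

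The resulting progressions are very sparse, and we cannot say anything about the primes along an individual one. Our key observation is that a sum of boundedly many of them, attached to independent values of $t$, is almost invariant under all integer shifts of size up to $N^{1/3+c}$. The concatenation theorem of Tao and Ziegler \cite{TZ1} then reduces Step \eqref{st3} to the Gowers uniformity of the primes in almost all short intervals, proved by Matom\"aki, Radziwi\l\l, Shao, Tao and Ter\"av\"ainen \cite{MRSTT}. The idea of combining concatenation with a sieve majorant comes from \cite{TZ2}, which concerns polynomial patterns.

\subsection{Open problems}

\subsubsection{The simultaneous exponent}
Presumably $\ome_\bP=1/k$ almost everywhere on $\cM$. For curves, our progressions become trivial once $\tau>1/(2k-1)$, so a different idea is needed.

\subsubsection{Zero--one laws}
Our multiplicative result is sharp only at the level of the exponent. It would be interesting to have a convergence--divergence criterion.

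\subsection*{Organisation}
The reduction to moment estimates is in \S\ref{framework}. We construct the progressions, and study their sums, in \S\ref{lattices}. Steps \eqref{st2} and \eqref{st3} occupy \S\ref{vN} and \S\ref{transference}, respectively. In \S\ref{end}, we carry out Step \eqref{st1} and assemble the proofs.

\subsection*{Notation}
Throughout, $N$ is an integer tending to infinity. Implied constants, and the decay rates in $o(1)$, may depend on the curve and on $k,\sigma,\tau,\bgam$, but not on the parameter $t$. We put $[H]=\{1,\ldots,H\}$ and $e(x)=e^{2\pi ix}$. We write $|\cdot|$ both for the supremum norm of a vector and for the Lebesgue measure of a subset of $\bR$. Coordinates in $\bR^{k+1}$ are indexed by $0,1,\ldots,k$. The \emph{distance} between two random variables is the total variation distance between their laws. Progressions and their sums are multisets.

\section{A general framework}\label{framework}

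Here we reduce Theorem \ref{main} to three statements of convergence in measure.

\subsection{Reduction to curves}

\begin{lem}\label{fibre}
It suffices to prove Theorem \ref{main} in a neighbourhood of each point of each smooth curve $(f_1(t),\ldots,f_k(t))$ such that, with $f_0=1$,
\begin{equation}\label{curve}
f_1(t)=t,\qquad f_i>0,\qquad (f_i/f_j)'\ne0\quad(i\ne j),
\end{equation}
and such that the Wronskian of $\bff=(f_0,\ldots,f_k)$ never vanishes.
\end{lem}

\begin{proof}
Let $\mathbf F$ be a local parametrisation of $\cM$ in $d$ variables, whose derivatives of orders $1,\ldots,l$ at $\bu_0$ span $\bR^k$. Put $\bz(t)=(t^{a_1},\ldots,t^{a_d})$, where $a_j=(l+1)^d+(l+1)^{j-1}$. Along $\bz(t)$, the monomials of degree at most $l$ become distinct powers of $t$ with exponents below $(l+1)^{d+1}$, and the Taylor remainder vanishes to at least that order. Hence every non-trivial linear combination of the components of $(1,\mathbf F(\bu_0+\bz(t)))$ has finite order at $t=0$. Choosing a basis of combinations with distinct orders, we see that the Wronskian has finite order too.

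Consequently, some fixed $t$-derivative of the Wronskian of $(1,\mathbf F(\bu+\bz(t)))$ is non-zero for all $(\bu,t)$ near $(\bu_0,0)$. For each such $\bu$, this Wronskian has finitely many zeros. Away from these, the zeros of $(f_i/f_j)'$ are isolated, as otherwise some non-trivial combination of $f_i$ and $f_j$ would vanish to infinite order. Near any remaining point we may use $f_1$ as the parameter, giving \eqref{curve}.

Thus, by hypothesis, for each $\bu$ near $\bu_0$ the conclusion holds at $\mathbf F(\bu+\bz(t))$ for almost all small $t$. By Fubini's theorem, it holds almost everywhere near $\mathbf F(\bu_0)$.
\end{proof}

Fix such a curve, and a small compact interval $I$ about a given point. As $k\tau<1$, we may assume that $\sigma\ge\tau$. As the conditions \eqref{range} are open, it is enough to obtain the upper bounds $p_0^{-\sigma+o(1)}$ and $p_0^{-\tau+o(1)}$. Define
\[
c=\frac{\min\{1-(2k-1)\tau,\ 1-\sigma-(k-1)\tau\}}{100k},
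\]
\[
\del_1=N^{-\sigma},\qquad\del=\del_2=\cdots=\del_k=N^{-\tau},\qquad L=N^{(1-\tau)/2-c},\qquad H=\lfloor N^{1/3+c}\rfloor.
\]
Then
\begin{equation}\label{params}
\frac{L^2}N=\del N^{-2c},\qquad L\del^{k-1}\ge N^{49kc},\qquad\frac LH\ge N^{31c},\qquad N\del_1\cdots\del_k\ge N^{100kc}.
\end{equation}
Fix a power of two $\ell>3k^2/c$, and put $s=k^\ell$ and $m_0=2^{3k+s+2}$.

\subsection{The weights}

Let $W=\prod_{p\le w}p$, where $w\to\infty$ sufficiently slowly with $N$. In particular, $W\le\log N$. Put $N'=\lceil5N\max_{t\in I}|\bff(t)|\rceil$. For $n\in[N']$, define
\[
\lam(n)=\frac{\varphi(W)}W\log(Wn+1)
\]
if $n>\sqrt N$ and $Wn+1$ is prime, and $\lam(n)=0$ otherwise.

Fix a smooth function $\chi:\bR\to[0,1]$, supported on $[-1,1]$, with $\chi(0)=1$. Put $c_\chi=\int_0^\infty\chi'(x)^2\d x$ and $R=N^{c/(20m_0)}$. For $n\in\bZ$, define
\[
\nu_0(n)=\frac{\varphi(W)\log R}{c_\chi W}\Biggl(\sum_{d\mid Wn+1}\mu(d)\chi\Bigl(\frac{\log d}{\log R}\Bigr)\Biggr)^2,\qquad\nu=\frac{1+\nu_0}2.
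\]
Then, for some constant $C_0$, we have
\[
0\le\lam\le C_0\nu,\qquad|\lam-1|\ll\nu
\]
on $[N']$. By the divisor bound, $\nu(n)\le N^{o(1)}$ when $n\ll N$.

A random vector $\bz$, with boundedly many integer coordinates, is \emph{spread} if $|\bz|\ll N$ and, for every $q\le N^c$, its reduction modulo $q$ is at distance $O(N^{-c})$ from uniform. Independent spread vectors together form a spread vector, and each coordinate of a spread vector is spread.

\begin{lem}[Linear forms]\label{LF}
Let $\bz$ be spread, let $m\le m_0$, and let $\psi_1,\ldots,\psi_m$ be distinct, non-zero linear forms with coefficients in $\{0,1\}$. Then
\[
\bE\,\nu(\psi_1(\bz))\cdots\nu(\psi_m(\bz))=1+o(1).
\]
\end{lem}

\begin{proof}
It suffices to prove this for $\nu_0$. No two of the forms are proportional, so when the coordinates of $\bz$ are independent and uniform on $[N]$ the assertion is a case of \cite[Proposition 8.3]{CFZ}. In general, expand the product into at most $R^{2m}$ terms. Each is a coefficient of size $O(\log^mN)$, times the indicator function of a congruence condition on $\bz$ to a modulus at most $R^{2m}$. The expectations for two spread vectors therefore differ by $O(R^{2m}N^{-c}\log^mN)=o(1)$.
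\end{proof}

\begin{rem}\label{wrap}
We also regard $\lam$ and $\nu$ as functions on $X=\bZ/N'\bZ$, by identifying $X$ with $[N']$. In averages over $X$, all arguments will be of the form $n+O(L)$, where $n$ is uniform. An argument leaves $[N']$ with probability $O(L/N)$, and our functions are bounded by $N^{o(1)}$, so Lemma \ref{LF} applies to these averages as well.
\end{rem}

\subsection{From moments to full measure}

For $t\in I$, let
\[
\Omega_t=\{\by\in\bR^{k+1}:N<y_0<2N,\quad0<y_0f_i(t)-y_i<\del_i\quad(1\le i\le k)\},
\]
and put
\[
Z=\int_{\Omega_t}y_0\d\by=\tfrac32N^2\del_1\del^{k-1},\qquad\be=W^{-1}(1,1+\gamma_1,\ldots,1+\gamma_k).
\]
For $g\in\{\lam,\nu\}$, define
\[
S_g(t)=\frac1Z\sum_{\substack{\bv\in\bZ^{k+1}\\\by=\bv+\be\in\Omega_t}}y_0\,g(v_0)\cdots g(v_k).
\]
If $S_\lam(t)>0$, then there are primes $p_i=Wv_i+1$ such that
\[
WN<p_0<2WN,\qquad0<p_0f_i(t)-p_i-\gamma_i<W\del_i\quad(1\le i\le k).
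\]
So Theorem \ref{main} will follow if $\limsup_{N\to\infty}A_N$ has full measure in $I$, where
\[
A_N=\{t\in I:S_\lam(t)>0\}.
\]
For a function $F$ on $I$, extended by zero, write
\[
\overline F(t)=\frac1{2r}\int_{-r}^rF(t+u)\d u,\qquad r=L/N.
\]

\begin{lem}[Full measure criterion]\label{criterion}
Suppose that $S_\nu$, $\overline{S_\nu}$ and $\overline{S_\lam}$ all converge to $1$ in measure on $I$. Then $\limsup_NA_N$ has full measure in $I$.
\end{lem}

\begin{proof}
There is a set $\cF$, of measure $o(1)$, outside which $S_\nu=1+o(1)$ uniformly. By Markov's inequality, $\overline{1_\cF}\to0$ in measure. Thus, for $t$ outside a set of measure $o(1)$, we have $\overline{S_\nu1_{I\setminus\cF}}(t)=1+o(1)$, and hence $\overline{S_\nu1_\cF}(t)=o(1)$. Since $S_\lam\le C_0^{k+1}S_\nu$, it follows that
\[
1+o(1)=\overline{S_\lam1_{I\setminus\cF}}(t)\le(C_0^{k+1}+o(1))\,\overline{1_{A_N}}(t)
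\]
outside a set of measure $o(1)$. Integrating over a fixed interval $J\subseteq I$ gives $|A_N\cap J|\ge C_0^{-k-1}|J|-o(1)$. Therefore $\limsup_NA_N$ has density at least $C_0^{-k-1}$ in every subinterval of $I$, and we conclude by the Lebesgue density theorem.
\end{proof}

\section{Progressions near the cone}\label{lattices}

\subsection{Typical parameters}

We use the following special cases of \cite[Proposition 3.4]{KM} and \cite[Theorem 1.4]{BKM}. In the latter, the bound on the derivative is taken to be a large multiple of $\max_iT_i$, so that it holds automatically.

\begin{thm}[Kleinbock--Margulis, Bernik--Kleinbock--Margulis]\label{QND}
Let $\balp$ be a smooth curve in $\bR^n$ whose first $n$ derivatives are linearly independent at some point, and let $I$ be a sufficiently small interval about that point.
\begin{enumerate}[(a)]
\item For any linear combination $\phi$ of $1,\alpha_1,\ldots,\alpha_n$, any interval $J\subseteq I$ and any $\eps>0$,
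\[
|\{t\in J:|\phi(t)|<\eps\sup\nolimits_J|\phi|\}|\ll\eps^{1/n}|J|.
\]
\item Let $0<\eta\le1\le T_1,\ldots,T_n$. The set of $t\in I$ such that $\|\bh\cdot\balp(t)\|\le\eta$, for some non-zero $\bh\in\bZ^n$ with $|h_i|\le T_i$ for all $i$, has measure
\[
O\bigl((\eta T_1\cdots T_n)^{1/((n+1)(2n-1))}\bigr).
\]
\end{enumerate}
\end{thm}

For distinct $i,j\in\{0,\ldots,k\}$, define a curve in $\bR^{k-1}$ by
\[
\balp_{ij}=\left(\frac{(f_m/f_j)'}{(f_i/f_j)'}\right)_{m\ne i,j}.
\]
Dividing a tuple of functions by a non-vanishing function preserves the non-vanishing of its Wronskian. Moreover, the Wronskian of $(1,\mathbf g)$ equals that of $\mathbf g'$. It follows that the Wronskian of $(1,\balp_{ij})$ never vanishes. We may therefore assume that Theorem \ref{QND} applies on $I$ to $(f_1,\ldots,f_k)$ and to every $\balp_{ij}$.

We say that $t\in I$ is \emph{typical} if the following two conditions hold.
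\begin{enumerate}[(T1)]
\item If $\mathbf0\ne\bh\in\bZ^k$, and $|h_i|\le N^{3c}/\del_i$ for all $i$, then
\[
\|h_1f_1(t)+\cdots+h_kf_k(t)\|>N^{3c-1}.
\]
\item If $\mathbf0\ne\bh\in\bZ^{k-1}$ and $|\bh|\le N^{5c}/\del$, then $\|\bh\cdot\balp_{ij}(t)\|>N^{6c}/L$ for all $i\ne j$.
\end{enumerate}
By Theorem \ref{QND}(b) and \eqref{params}, the set $\cE$ of atypical $t$ satisfies
\begin{equation}\label{atypical}
|\cE|\ll N^{-c/(3k^2)}.
\end{equation}
We write $\bE_t$ for the average over $t\in I\setminus\cE$.

\subsection{Short bases}

For $\by\in\bR^{k+1}$ and $2\le i\le k$, put
\[
\rho_i(\by)=f_i(t)y_0+f_i'(t)(y_1-ty_0)-y_i.
\]
These forms cut out the plane spanned by $\bff(t)$ and $\bff'(t)$. Define norms
\begin{align*}
|\by|_t^*&=\max\left\{\frac{|y_0|}N,\ \max_{1\le i\le k}\frac{|y_0f_i(t)-y_i|}{\del_i}\right\},\\
|\by|_t&=\max\left\{\frac{|y_0|}N,\ \frac{|y_1-ty_0|}L,\ \max_{2\le i\le k}\frac{|\rho_i(\by)|}\del\right\},
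\end{align*}
and let $\Gamma_j=\{\bv\in\bZ^{k+1}:v_j=0\}$, which we identify with $\bZ^k$.

\begin{lem}\label{bases}
If $i\ne j$ and $y_j=0$, then
\begin{equation}\label{compare}
|\by|_t\asymp\max\left\{\frac{|y_i|}L,\ \frac{|(y_m)_{m\ne i,j}-y_i\balp_{ij}(t)|}\del\right\}.
\end{equation}
If $t$ is typical, then each $\Gamma_j$ has a basis of vectors with $|\cdot|_t\ll N^{-3c}$. The same is true of $\bZ^{k+1}$, for either of the two norms.
\end{lem}

\begin{proof}
Let $\bu=\bff'-(f_j'/f_j)\bff$, evaluated at $t$. Then $u_m=f_j\cdot(f_m/f_j)'$, so $|u_i|\asymp1$ by \eqref{curve}. Also $|\bu|_t\ll1/L$. Suppose $|\by|_t\le1$. Then
\[
\by=y_0\bff+(y_1-ty_0)\bff'+O(\del),
\]
and the equation $y_j=0$ turns this into $\by=(y_1-ty_0)\bu+O(\del)$. Hence the right-hand side of \eqref{compare} is $O(1)$. Conversely, if the right-hand side is at most $1$ then $\by=(y_i/u_i)\bu+O(\del)$, whence $|\by|_t\ll1$.

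By Mahler's transference theorem, a lattice has a basis of norm $O(N^{-3c})$ as soon as every non-zero vector of the dual lattice has dual norm $\gg N^{3c}$. For $\Gamma_j$, by \eqref{compare}, the dual norm of $(h_0,\bh)\in\bZ\times\bZ^{k-1}$ is comparable to
\[
\max\{L|h_0+\bh\cdot\balp_{ij}(t)|,\ \del|\bh|\},
\]
so this follows from (T2). Since $\Gamma_0+\Gamma_1=\bZ^{k+1}$, we also obtain the assertion for $\bZ^{k+1}$ and $|\cdot|_t$. For $|\cdot|_t^*$, the dual norm of $(h_0,\ldots,h_k)$ is comparable to
\[
\max\{N|h_0+h_1f_1(t)+\cdots+h_kf_k(t)|,\ \del_1|h_1|,\ldots,\del_k|h_k|\},
\]
and we use (T1).
\end{proof}

\begin{lem}\label{count}
Consider a norm on $\bR^m$ whose unit ball has volume $V$, and suppose that $\bZ^m$ has a basis of norm $O(N^{-3c})$. Let $\cK$ be a convex set of diameter $O(1)$ in this norm. Then, for $q\le N^c$, each residue class modulo $q$ has
\[
q^{-m}(\vol\cK+O(N^{-2c}V))
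\]
points in $\cK$.

Suppose further that $\vol\cK\gg V$, and that the points of $\cK$ have coordinates $O(N)$. If $\bv$ is uniform on $\cK\cap\bZ^m$ then $\bv$ is spread, and it is at distance $O(N^{-c})$ from $\bv+\bh$ for any $\bh\in\bZ^m$ of norm $O(N^{-c})$.
\end{lem}

\begin{proof}
After a linear change of variables, the norm is comparable to the Euclidean norm. Now $q\bZ^m$ has a fundamental cell of diameter $O(N^{-2c})$, and for $\eps\ll1$ the $\eps$-neighbourhood of the boundary of $\cK$ has volume $O(\eps V)$. This proves the first claim, and that $\bv$ is spread. For the last claim, apply the first to $\cK\cap(\cK+\bh)$, which has volume $\vol\cK-O(N^{-c}V)$.
\end{proof}

Let $t$ be typical. By Lemma \ref{bases} and reduction theory, there is a basis $\bb_1,\ldots,\bb_k$ of $\Gamma_j$ such that $|\bb_a|_t\ll N^{-3c}$ and $|\sum_an_a\bb_a|_t\asymp\max_a|n_a||\bb_a|_t$. Define
\[
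P_j(t)=\left\{n_1\bb_1+\cdots+n_k\bb_k:n_a\in\bZ,\quad|n_a|\le\lfloor N^{-c}/|\bb_a|_t\rfloor\right\}.
\]
We choose the bases measurably in $t$. For a given $N$, only finitely many bases and side lengths occur. The side lengths are $\gg N^{2c}$, so a uniformly random $\bh\in P_j(t)$ is spread in $\Gamma_j$. It satisfies $|\bh|_t\ll N^{-c}$, and hence $|\bh|\ll L$.

For $i\ne j$, let $Q_{ij}(t)$ be the projection of $P_j(t)$ to the $i$th coordinate, which is a progression of rank $k$ in $\bZ$. If $Q$ is a progression and $\eps>0$, then $\eps Q$ denotes the progression with the same generators, and with side lengths multiplied by $\eps$.

\subsection{Sums of progressions}

We now prove the key geometric fact.

\begin{thm}[Shift invariance]\label{sums}
Fix $\eps>0$ and $i$. For all typical $t_1,\ldots,t_\ell$, outside a subset of $I^\ell$ of measure $o(1)$, the following holds. If $j_1,\ldots,j_\ell\ne i$, and $h$ is uniform on
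\[
\eps Q_{ij_1}(t_1)+\cdots+\eps Q_{ij_\ell}(t_\ell),
\]
then $h$ is at distance $O_\eps(N^{-2c})$ from $h+a$ for every $a\in[H]$.
\end{thm}

Put $\eta=N^{4c}/L$ and $T=N^{4c}/\del$. We first show that a given frequency resonates with few values of $t$. The device of enlarging intervals is borrowed from the inhomogeneous transference principle of Beresnevich and Velani \cite{BV}.

\begin{lem}\label{resonance}
Let $i\ne j$ and $\|\theta\|\ge N^{6c}/L$. The set of $t\in I$ such that
\[
\|\theta+\bh\cdot\balp_{ij}(t)\|\le2\eta,
\]
for some $\bh\in\bZ^{k-1}$ with $|\bh|\le T$, has measure $O(N^{-c/(3k^2)})$, uniformly in $\theta$.
\end{lem}

\begin{proof}
For $h_0\in\bZ$ and $|\bh|\le T$, let $\phi=\theta+h_0+\bh\cdot\balp_{ij}$. The components of $(1,\balp_{ij})$ are linearly independent on $I$, so $\sup_I|\phi|\gg\|\theta\|$. Thus $\sup_I|\phi|>N^c\eta$ for large $N$. Consequently, each component $J$ of $\{t\in I:|\phi(t)|<N^c\eta\}$ satisfies $\sup_J|\phi|=N^c\eta$, and Theorem \ref{QND}(a) gives
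\begin{equation}\label{small}
|\{t\in J:|\phi(t)|\le2\eta\}|\ll N^{-c/(k-1)}|J|.
\end{equation}

Consider all of these intervals $J$, as $(h_0,\bh)$ varies. If $t$ lies in two of them, then subtracting the two inequalities contradicts (T2), so $t\in\cE$. Hence the intervals with $|J\cap\cE|\le|J|/2$ have total length at most $2|I|$, and by \eqref{small} they contribute $O(N^{-c/(k-1)})$. By the Hardy--Littlewood maximal inequality, the union of the other intervals has measure $O(|\cE|)$. Now apply \eqref{atypical}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sums}]
Say that $\theta\in\bR/\bZ$ \emph{resonates} with $t$ if $\|\theta+\bh\cdot\balp_{ij}(t)\|\le\eta$ for some $j\ne i$ and some $|\bh|\le T$. Discard the tuples $(t_1,\ldots,t_\ell)$ for which some $\theta$ with $\|\theta\|\ge2N^{6c}/L$ resonates with every $t_m$. Rounding $\theta$ to a multiple of $1/N$ and applying Lemma \ref{resonance}, we see that the discarded set has measure $O(N^{1-\ell c/(3k^2)})=o(1)$.

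Put $L'=N^{-3c}L$ and $\del'=N^{-3c}\del$. Fix a smooth, even function $\Delta\ge0$, supported on $[-1,1]$, with $\hat\Delta\ge0$ and $\hat\Delta(0)=1$. For $1\le m\le\ell$, write $\balp=\balp_{ij_m}(t_m)$ and
\[
\beta_m(n)=\Delta\Bigl(\frac n{L'}\Bigr)\sum_{\bz\in\bZ^{k-1}}\prod_{b=1}^{k-1}\Delta\Bigl(\frac{z_b-n\alpha_b}{\del'}\Bigr)\qquad(n\in\bZ).
\]
By Poisson summation,
\[
\hat\beta_m(\theta):=\sum_n\beta_m(n)e(-n\theta)=L'(\del')^{k-1}\sum_{h_0,\bh}\hat\Delta(L'(\theta+h_0+\bh\cdot\balp))\prod_{b=1}^{k-1}\hat\Delta(\del'h_b).
\]
Thus $0\le\hat\beta_m\ll N$. By \eqref{params}, we have $\hat\beta_m(\theta)\gg1$ when $|\theta|$ is at most a small constant times $1/L'$. If $\theta$ does not resonate with $t_m$, then in every term some argument of $\hat\Delta$ exceeds $N^c$ in absolute value, so $\hat\beta_m(\theta)\ll_AN^{-A}$ for all $A$.

Let $a\in[H]$, and consider
\[
\beta_1*\cdots*\beta_\ell(a)=\int_{-1/2}^{1/2}\hat\beta_1(\theta)\cdots\hat\beta_\ell(\theta)\cos(2\pi a\theta)\d\theta.
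\]
The range $|\theta|\ge2N^{6c}/L$ contributes $O_A(N^{\ell-A})$. On the complementary range, \eqref{params} ensures that the cosine is at least $1/2$, so the contribution is $\gg1/L'$. The convolution is therefore positive, and $a=n_1+\cdots+n_\ell$ with $\beta_m(n_m)>0$ for all $m$.

By \eqref{compare}, each $n_m$ is the $i$th coordinate of some $\bv_m\in\Gamma_{j_m}$ with $|\bv_m|_{t_m}\ll N^{-3c}$. In the basis defining $P_{j_m}(t_m)$, each coordinate of $\bv_m$ is $O(N^{-2c})$ times the corresponding side length. So translation by $\bv_m$ moves the uniform distribution on $\eps P_{j_m}(t_m)$ by $O_\eps(N^{-2c})$. Projecting, and summing over $m$, completes the proof.
\end{proof}

\section{A generalised von Neumann theorem}\label{vN}

For $g:X\to\bR$ and finite multisets $Q_1,\ldots,Q_d$ of integers, the \emph{box norm} is given by
\[
\|g\|_{Q_1,\ldots,Q_d}^{2^d}=\bE_{n\in X}\,\bE_{h_j^0,h_j^1\in Q_j}\prod_{\ome\in\{0,1\}^d}g(n+h_1^{\ome_1}+\cdots+h_d^{\ome_d}).
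\]
The inner average is non-negative for each $n$. If we place a different function at each vertex $\ome$ then, by the Gowers--Cauchy--Schwarz inequality \cite[Appendix B]{GT}, the full average is at most the product of their box norms. We write $\|g\|_{i,t}$ for the box norm along the $k$ progressions $Q_{ij}(t)$, $j\ne i$. The aim of this section is Step \eqref{st2}.

\begin{thm}[Control by box norms]\label{control}
Let $t$ be typical. Let $\cK\subset[N^{2/3},N'/2]^{k+1}$ be convex, with diameter $O(1)$ in the norm $|\cdot|_t$, and with $\vol\cK\gg NL\del^{k-1}$. If $\bv$ is uniform on $\cK\cap\bZ^{k+1}$, then
\[
\bE\,\lam(v_0)\cdots\lam(v_k)=1+O\Bigl(\max_i\|\lam-1\|_{i,t}\Bigr)+o(1).
\]
\end{thm}

We require a version of the weighted Cauchy--Schwarz inequality of \cite[Appendix B]{GT}. Let $y,x_1,\ldots,x_d$ be independent, finitely supported random variables. Take independent copies $x_j^0,x_j^1$ of each $x_j$, and write $x^\ome=(x_j^{\ome_j})_j$.

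\begin{lem}\label{CS}
Let $F,b_1,\ldots,b_m$ be real functions of $(y,x)$. Suppose that $|b_a|\ll\nu_a$, where $b_a$ and $\nu_a$ depend only on $y$ and $(x_j)_{j\in S_a}$, for some $S_a\subsetneq[d]$. Put
\[
\cW=\prod_{a\le m}\ \prod_{\ome\in\{0,1\}^{S_a}}\nu_a(y,x^\ome),
\]
and assume that every subproduct of $\cW$ has expectation $O(1)$. Then
\[
|\bE\,Fb_1\cdots b_m|^{2^d}\ll\bE\,\cW\prod_{\ome\in\{0,1\}^d}F(y,x^\ome).
\]
\end{lem}

\begin{proof}
For $0\le j\le d$, duplicate only $x_1,\ldots,x_j$, and put
\[
E_j=\bE\prod_{\ome\in\{0,1\}^j}\Bigl(F\prod_{a:\,S_a\supseteq[j]}b_a\Bigr)(y,x^\ome)\prod_{a:\,S_a\not\supseteq[j]}\ \prod_{\ome\in\{0,1\}^{S_a\cap[j]}}\nu_a(y,x^\ome).
\]
Let $j<d$. The factors with $j+1\notin S_a$ do not involve $x_{j+1}$, and their product is bounded by a constant times
\[
U_j=\prod_{a:\,j+1\notin S_a}\ \prod_{\ome\in\{0,1\}^{S_a\cap[j]}}\nu_a(y,x^\ome).
\]
Average the other factors over $x_{j+1}$, and apply Cauchy--Schwarz with weight $U_j$. This gives $E_j^2\ll\bE[U_j]E_{j+1}\ll E_{j+1}$. Hence $E_0^{2^d}\ll E_d$, as claimed.
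\end{proof}

\begin{proof}[Proof of Theorem \ref{control}]
Put $g=\lam-1$. By telescoping, it suffices to bound
\[
\Theta=\bE\,g(v_i)\prod_{j\ne i}g_j(v_j),\qquad g_j\in\{\lam,1\}.
\]
Let $\bh_0,\ldots,\bh_k$ be independent of each other and of $\bv$, with $\bh_j=(h_{j,0},\ldots,h_{j,k})$ uniform on $P_j(t)$. By Lemmas \ref{bases} and \ref{count}, the vector $\bv$ is spread, and replacing it by $\bv+\bh_0+\cdots+\bh_k$ changes $\Theta$ by $o(1)$. As $h_{j,j}=0$, the $j$th factor then does not depend on $\bh_j$.

Apply Lemma \ref{CS} with $y=(\bv,\bh_i)$ and $x=(\bh_j)_{j\ne i}$, majorising each $g_j$ by $\nu$. This gives
\[
|\Theta|^{2^k}\ll\bE\,\cW G+o(1),
\]
where
\[
G=\prod_{\ome\in\{0,1\}^k}g\Bigl(v_i+\sum_{j\ne i}h_{j,i}^{\ome_j}\Bigr),\qquad
\cW=\prod_{j\ne i}\ \prod_{\ome\in\{0,1\}^{k-1}}\nu\Bigl(v_j+h_{i,j}+\sum_{m\ne i,j}h_{m,j}^{\ome_m}\Bigr).
\]
The hypothesis on subproducts holds by Lemma \ref{LF}.

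Observe that $G$ does not involve $\bh_i$, whereas every form in $\cW$ does. Let $\cW'=\bE_{\bh_i}\cW$, and let $U$ be $G$ with $g$ replaced by $\nu$. Expanding $(\cW')^2$ using two independent copies of $\bh_i$ still produces distinct forms, so Lemma \ref{LF} yields
\[
\bE\,U(\cW')^a=1+o(1)\qquad(a=0,1,2).
\]
Hence $\bE\,U(\cW'-1)^2=o(1)$. As $|G|\ll U$, Cauchy--Schwarz now gives $\bE\,\cW G=\bE\,G+o(1)$.

Finally, by \eqref{compare} and Lemma \ref{count} applied to $\Gamma_i$, at most $O(L\del^{k-1})$ lattice points in $\cK$ have a given $i$th coordinate. So $v_i$ takes each value with probability $O(1/N)$. The expectation of $G$ given $v_i$ is non-negative, whence $\bE\,G\ll\|g\|_{i,t}^{2^k}$.
\end{proof}

\section{Uniformity transference}\label{transference}

We come to Step \eqref{st3}.

\begin{thm}[Uniformity along the progressions]\label{uniform}
For $0\le i\le k$, we have
\[
\bE_t\|\lam-1\|_{i,t}^{2^k}=o(1).
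\]
\end{thm}

Fix $i$, and put $g=\lam-1$. Let $\|\cdot\|_U$ be the box norm along $s$ copies of $[H]$. Inner products and $L^p$ norms on $X$ are taken with respect to the uniform probability measure.

\subsection{Bounded functions}

The following is a special case of the qualitative Bessel inequality for box norms \cite[Theorem 1.24]{TZ1}.

\begin{thm}[Tao--Ziegler]\label{TZ}
For $d,r_0\in\bN$, there is a function $\xi$, with $\xi(\eps)\to0$ as $\eps\to0$, that has the following property. Let $Q_{a,1},\ldots,Q_{a,d}$ be symmetric progressions in $\bZ$ of rank at most $r_0$, where $a$ runs over a finite set, and let $\phi:X\to[-1,1]$. If
\[
\bE_{a,a'}\|\phi\|_{(\eps Q_{a,j}+\eps Q_{a',j'})_{j,j'\le d}}\le\eps,
\]
then $\bE_a\|\phi\|_{Q_{a,1},\ldots,Q_{a,d}}\le\xi(\eps)$. The function $\xi$ depends only on $d$ and $r_0$.
\end{thm}

This also applies to our averages over $t$. Indeed, only finitely many progressions occur for each $N$, and we can approximate their probabilities by rationals and repeat indices.

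\begin{lem}\label{bounded}
Suppose $\phi=\phi_N:X\to[-1,1]$ satisfies $\|\phi\|_U=o(1)$ along a sequence of $N\to\infty$. Then $\bE_t\|\phi\|_{i,t}=o(1)$ along that sequence.
\end{lem}

\begin{proof}
Let $B_m(\eps)$ be the average, over typical $t_1,\ldots,t_m$, of the box norm of $\phi$ along the $k^m$ progressions
\[
\eps Q_{ij_1}(t_1)+\cdots+\eps Q_{ij_m}(t_m)\qquad(j_1,\ldots,j_m\ne i).
\]
Take $m=\ell$, so that there are $s$ progressions, and fix $\eps>0$. For the tuples furnished by Theorem \ref{sums}, adding $[H]$ to each progression changes the $2^s$th power of the norm by $o(1)$. The new expression is an average of box inner products, along $[H],\ldots,[H]$, of translates of $\phi$. It is therefore at most $\|\phi\|_U^{2^s}$. Hence $B_\ell(\eps)=o(1)$.

If $B_{2m}(\eps)=o(1)$ for every fixed $\eps$ then, by Theorem \ref{TZ}, so is $B_m(\eps)$. As $\ell$ is a power of two, we arrive at $B_1(1)=o(1)$.
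\end{proof}

\subsection{Primes in short intervals}

Put $\Lambda_W(n)=\frac{\varphi(W)}W\Lambda(Wn+1)$. For an interval $J$, the normalised Gowers norm is $\|\phi\|_{U^s(J)}=\|\phi1_J\|_{U^s(\bZ)}/\|1_J\|_{U^s(\bZ)}$. Our one deep input about primes is the following weak form of \cite[Theorem 1.3]{MRSTT}.

\begin{thm}[Matom\"aki--Radziwi\l\l--Shao--Tao--Ter\"av\"ainen]\label{short}
Fix $s\in\bN$ and $\eps,\eps'>0$. Let $w$ be sufficiently large, let $Y$ be sufficiently large in terms of $w$, and suppose $Y^{1/3+\eps}\le H'\le Y^{1-\eps}$. Then
\[
\|\Lambda_W-1\|_{U^s((x,x+H'])}\le\eps'
\]
for all $x\in[Y,2Y]$ outside a set of measure at most $\eps'Y$.
\end{thm}

\begin{lem}\label{local}
We have $\|g\|_U=o(1)$.
\end{lem}

\begin{proof}
Write $\|g\|_U^{2^s}=\bE_nG(n)$, where $G(n)$ is the inner average. Apply Theorem \ref{short} dyadically, with $H'=sH$ and $N/\log N\le Y\le N'$. Since $w$ grows slowly, we obtain
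\[
\|\Lambda_W-1\|_{U^s((n,n+sH])}=o(1)
\]
for all but $o(N)$ values of $n\in[N']$. Lemma \ref{LF} gives $\bE_nG(n)^2\ll1$, so the exceptional values contribute $o(1)$. On the other values we may replace $g$ by $\Lambda_W-1$ at a total cost of $o(1)$, because of Remark \ref{wrap} and because $\lam=\Lambda_W$ at all but $O(N^{2/3})$ points of $[N']$.

Given $n$, regard $\phi=(\Lambda_W-1)(n+\cdot)1_{[sH]}$ as a function on $\bZ/3sH\bZ$. It remains to bound
\[
H^{-2s}\sum_{x^0,x^1\in[H]^s}\ \prod_{\ome\in\{0,1\}^s}\phi(x_1^{\ome_1}+\cdots+x_s^{\ome_s}).
\]
Summing first over any one pair $x_j^0,x_j^1$ exhibits this as a sum of squares, so it cannot decrease when the range of another pair is enlarged. As $s\ge2$, we may successively enlarge every range to $\bZ/3sH\bZ$. The result is $O(\|\Lambda_W-1\|^{2^s}_{U^s((n,n+sH])})$.
\end{proof}

\subsection{Unbounded functions}

We cannot apply Lemma \ref{bounded} to $g$, as it is unbounded. Instead, we use that lemma to approximate a dual function. The use of separation and polynomial approximation here follows Gowers \cite{Gow} and Reingold--Trevisan--Tulsiani--Vadhan \cite{RTTV}. The use of a class of functions that is closed under products follows \cite{CFZ}.

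For typical $t$, define
\[
D_t(n)=\bE_{h_j^0,h_j^1\in Q_{ij}(t)}\prod_{\mathbf0\ne\ome\in\{0,1\}^k}g\Bigl(n+\sum_{j\ne i}(h_j^{\ome_j}-h_j^0)\Bigr),
\]
and put $D=\bE_tD_t$. Theorem \ref{uniform} asserts that $\langle g,D\rangle=o(1)$.

Let $\cD$ be the convex hull of the functions
\begin{equation}\label{Phi}
\Phi(n)=\bE_{x\in[H]^s}\prod_{j\le s}b_j(n-x_1-\cdots-x_s,x),
\end{equation}
where $b_j:X\times\bZ^s\to[-1,1]$ does not depend on $x_j$ through its second argument. This set is compact and symmetric, it contains $1$, and its elements are bounded by $1$.

\begin{lem}\label{class}
\begin{enumerate}[(a)]
\item If $\phi:X\to\bR$ and $\Phi\in\cD$, then $\langle\phi,\Phi\rangle\ll\|\phi\|_U$.
\item If $|\phi|\le1$, then $\langle\phi,\Phi\rangle\ge\|\phi\|_U^{2^s}$ for some $\Phi\in\cD$.
\item If $\Phi,\Phi'\in\cD$, then $\Phi\Phi'\in2^s\cD$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\Phi$ as in \eqref{Phi}, we have
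\[
\langle\phi,\Phi\rangle=\bE_{y,x}\,\phi(y+x_1+\cdots+x_s)\prod_jb_j(y,x).
\]
Thus (a) follows from Lemma \ref{CS}, with majorants equal to $1$. For (b), fix by averaging a suitable value of $x^1$ in the definition of $\|\phi\|_U^{2^s}$. Then let $b_j$ be the product of the factors for which $j$ is the least index with $\ome_j=1$.

For (c), we may take $\Phi,\Phi'$ to be of the form \eqref{Phi}, with averaging variables $x$ and $x'=x+z$. Writing $y=n-x_1-\cdots-x_s$, we have
\[
\Phi\Phi'(n)=H^{-s}\sum_{|z|<H}\bE_x\prod_{j\le s}b_j(y,x)\,b_j'(y-z_1-\cdots-z_s,x+z)\,1_{[H]}(x_{j+1}+z_{j+1}),
\]
with indices modulo $s$. For each $z$, the average is of the form \eqref{Phi}, and there are fewer than $(2H)^s$ values of $z$.
\end{proof}

\begin{lem}\label{orth}
We have $\|D\|_4\ll1$. Moreover, uniformly for $\Phi\in\cD$,
\[
\langle\nu-1,D^m\Phi\rangle=o(1)\qquad(m=0,1,2).
\]
\end{lem}

\begin{proof}
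Expand a product $D_{t_1}\cdots D_{t_m}$ using independent variables $h_{a,j}^0,h_{a,j}^1\in Q_{ij}(t_a)$, all of which are spread. On substituting $n=y+\sum_{a,j}h_{a,j}^0$, the factors become
\begin{equation}\label{factors}
g\Bigl(y+\sum_jh_{a,j}^{\ome_j}+\sum_{a'\ne a}\sum_jh_{a',j}^0\Bigr)\qquad(a\le m,\ \ome\ne\mathbf0).
\end{equation}
These forms are distinct, so the case $m=4$ and Lemma \ref{LF} give $\|D\|_4\ll1$.

Now let $m\le2$, and let $\Phi$ be as in \eqref{Phi}. In $\langle\nu-1,D_{t_1}\cdots D_{t_m}\Phi\rangle$, substitute
\[
n=y+\sum_{a,j}h_{a,j}^0+x_1+\cdots+x_s.
\]
This adds $x_1+\cdots+x_s$ to each argument in \eqref{factors}. Apply Lemma \ref{CS} with $F=\nu(n)-1$, duplicating the $mk+s$ variables $h_{a,j}^0$ and $x_j$. This is permissible: the factor indexed by $(a,\ome)$ is majorised by $\nu$ and omits $h^0_{a,j}$ whenever $\ome_j=1$, while $b_j$ is majorised by $1$ and omits $x_j$.

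We obtain the average of a product of $2^{mk+s}$ factors $\nu-1$ and some factors $\nu$, with at most $m_0$ factors in all. Each argument is the sum of $y$, one of the two copies of each $x_j$ and, for each $(a,j)$, either $h_{a,j}^1$ or one of the two copies of $h_{a,j}^0$. The variables $h^1_{a,j}$ that appear determine the factor from which the argument came, so the forms are distinct. On multiplying out the factors $\nu-1$ and applying Lemma \ref{LF}, the main terms cancel, leaving $o(1)$. Finally, average over $t_1,\ldots,t_m$ and take convex combinations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
Fix $\eps\in(0,1)$. By Lemma \ref{LF}, we have $\|g\|_{i,t}\ll\|\nu\|_{i,t}\ll1$. The Gowers--Cauchy--Schwarz inequality therefore gives $\langle\phi,D\rangle\ll\bE_t\|\phi\|_{i,t}$ for any $\phi$. By Lemma \ref{bounded}, there exists $\eps_1>0$ such that, for all large $N$,
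\[
|\phi|\le1\quad\text{and}\quad\|\phi\|_U\le\eps_1\qquad\Longrightarrow\qquad|\langle\phi,D\rangle|\le\eps.
\]
If instead $|\phi|\le1$ and $\|\phi\|_U>\eps_1$, then we use $\|D\|_1\ll1$ and Lemma \ref{class}(b). Altogether, for some $K=K(\eps)$,
\[
\langle\phi,D\rangle\le\eps\|\phi\|_\infty+K\max_{\Phi\in\cD}\langle\phi,\Phi\rangle\qquad(\phi:X\to\bR).
\]
The right-hand side is the support function of the compact, convex set $\{E:\|E\|_1\le\eps\}+K\cD$. By separation, this set contains $D$. That is, $\|D-\Phi\|_1\le\eps$ for some $\Phi\in K\cD$.

Let $\pi$ be the nearest-point map from $\bR$ to $[-\eps^{-1/4},\eps^{-1/4}]$. Choose a polynomial $\mathcal P$, depending only on $\eps$, such that $|\mathcal P-\pi|\le\eps$ on $[-K,K]$, and put $\Psi=\mathcal P(\Phi)$. By Lemma \ref{class}(c), both $\Psi$ and $\Psi^2$ lie in $K'\cD$, for some $K'=K'(\eps)$. Moreover,
\[
\|D-\pi(D)\|_2^2\le\eps^{1/2}\|D\|_4^4,\qquad\|\pi(D)-\pi(\Phi)\|_2^2\le2\eps^{-1/4}\|D-\Phi\|_1,
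\]
so $\|D-\Psi\|_2^2\ll\eps^{1/2}$. Expanding the square and using Lemma \ref{orth},
\[
\langle\nu,(D-\Psi)^2\rangle=\|D-\Psi\|_2^2+o(1)\ll\eps^{1/2}+o(1).
\]
Since $|g|\ll\nu$, Cauchy--Schwarz yields $\langle g,D-\Psi\rangle\ll\eps^{1/4}+o(1)$. On the other hand, $\langle g,\Psi\rangle=o(1)$ by Lemmas \ref{local} and \ref{class}(a). As $\eps$ was arbitrary, we conclude that $\langle g,D\rangle=o(1)$.
\end{proof}

\section{The endgame}\label{end}

To prove Theorem \ref{main}, it remains to verify the hypotheses of Lemma \ref{criterion}.

\subsection{The sieve count}

Let $t$ be typical. The set $\Omega_t$ has diameter $O(1)$ in the norm $|\cdot|_t^*$, whose unit ball has volume $\asymp Z/N$. Write $y_0=\int_0^{2N}1_{y_0>Y}\d Y$, and apply Lemmas \ref{bases} and \ref{count} to the convex sets $(\Omega_t\cap\{y_0>Y\})-\be$. For $q\le N^c$, the total of the weights $y_0/Z$ over any residue class of $\bv$ modulo $q$ is then
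\[
q^{-k-1}(1+O(N^{-2c})).
\]
Up to a factor $1+o(1)$, these weights therefore form the law of a spread vector. Lemma \ref{LF} gives $S_\nu(t)=1+o(1)$. By \eqref{atypical}, we have $S_\nu\to1$ in measure.

\subsection{The local first moments}

By \eqref{atypical} and Theorem \ref{uniform}, we may discard a set of measure $o(1)$ and assume that $t$ is typical, that $[t-r,t+r]\subseteq I$, and that $\max_i\|\lam-1\|_{i,t}=o(1)$.

Let $g\in\{\lam,\nu\}$. In the integral defining $\overline{S_g}(t)$, make for each $\by=\bv+\be$ the substitution $z=y_0(t+u)-y_1$. Then $\d z=y_0\d u$, so
\begin{equation}\label{window}
\overline{S_g}(t)=\frac1{2rZ}\int_0^{\del_1}\sum_{\bv+\be\in\cK_z}g(v_0)\cdots g(v_k)\d z,
\end{equation}
where $\cK_z$ is the set of $\by$ satisfying
\begin{equation}\label{base}
N<y_0<2N,\qquad|y_1-ty_0+z|\le ry_0
\end{equation}
and
\[
0<y_0f_i\Bigl(\frac{y_1+z}{y_0}\Bigr)-y_i<\del\qquad(2\le i\le k).
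\]
Under \eqref{base}, Taylor's theorem gives
\[
y_0f_i\Bigl(\frac{y_1+z}{y_0}\Bigr)-y_i=\rho_i(\by)+f_i'(t)z+O(Nr^2),
\]
and $Nr^2=\del N^{-2c}$ by \eqref{params}. Hence $\cK_z^-\subseteq\cK_z\subseteq\cK_z^+$, where $\cK_z^\pm$ is defined by \eqref{base} and
\[
\mp\del N^{-c}<\rho_i(\by)+f_i'(t)z<\del\pm\del N^{-c}\qquad(2\le i\le k).
\]

The sets $\cK_z^\pm-\be$ are convex, have volume $(3+o(1))rN^2\del^{k-1}$, and satisfy the hypotheses of Theorem \ref{control}. By Lemma \ref{count}, the number of lattice points in each is asymptotic to its volume. The mean of $g(v_0)\cdots g(v_k)$ over these points is $1+o(1)$, uniformly in $z$. For $g=\nu$ this follows from Lemma \ref{LF}, and for $g=\lam$ it follows from Theorem \ref{control}. As $g\ge0$, we deduce from \eqref{window} that
\[
\overline{S_g}(t)=(1+o(1))\frac{3rN^2\del_1\del^{k-1}}{2rZ}=1+o(1).
\]
Lemmas \ref{fibre} and \ref{criterion} now give Theorem \ref{main}.

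\subsection{The corollaries}

Take $\bgam=\mathbf0$. The lower bounds in Corollary \ref{exponents} follow from Theorem \ref{main}, applied along a sequence with $\sigma=\tau\to1/(2k-1)$, and along a sequence with $\sigma+(k-1)\tau\to1$. The upper bounds follow from Theorem \ref{KMthm}, since $\|p_0x_i\|\le|p_0x_i-p_i|$.

For Corollary \ref{veronese}, we may assume that $k\ge2$, and apply Theorem \ref{main} to the curve $\{(x,x^2,\ldots,x^k):x>0\}$. The inequalities $0<p_0x^i-p_i<1$ force $p_i=\lfloor p_0x^i\rfloor$.

\end{document}
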